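\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ha}{Ha}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\U}{\mathsf U}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\noindent}

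\begin{document}

\title[Irrationality of moduli of K3 surfaces]{The degree of irrationality of moduli spaces of K3 surfaces and of Shimura varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathcal F_d$ be the moduli space of polarized K3 surfaces of degree $2d$. Agostini, Barros and Lai bounded its degree of irrationality by $O(d^{14+\varepsilon})$. We prove that this degree is $d^{10+o(1)}$. The result comes from a lower bound, linear in the volume, for the degree of irrationality of all Shimura varieties of Hodge type with irreducible domain, compact or not. This extends Abramovich's gonality bound for modular curves to higher dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Moduli of K3 surfaces}
Let $\mathcal F_d$ be the moduli space of complex K3 surfaces with a primitive polarization of degree $2d$. It is an irreducible variety of dimension $19$, and it is of general type for $d>61$ by \cite{GHS07a}.

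Recall that the \emph{degree of irrationality} $\irr(Y)$ of an $n$-dimensional variety $Y$ is the least degree of a dominant rational map $Y\dashrightarrow\mathbb P^n$. Donagi proposed to estimate it for the moduli spaces of curves and of abelian varieties \cite[Problem~4.4]{BDELU}. Agostini, Barros and Lai \cite{ABL} studied the growth of $\irr(\mathcal F_d)$. They obtained the upper bound $O(d^{14+\varepsilon})$, and $O(d^{10})$ along three infinite sets of degrees. Our first result determines the exponent.

\begin{thma}
There is a constant $C>0$ such that for all $d\ge1$,
$$\frac{d^{10}}{C\,(1+\nu(d))^{C}}\le\irr(\mathcal F_d)\le C\,d^{10},$$
where $\nu(d)$ is the number of distinct primes dividing $d$.
\end{thma}

Thus $\irr(\mathcal F_d)=d^{10+o(1)}$. The order of growth is exactly $d^{10}$ when $\nu(d)$ stays bounded.

\subsection{The general Hodge type case}
The variety $\mathcal F_d$ is birational to an arithmetic quotient whose volume is comparable to $d^{10}$. Theorem~A is therefore analogous to Abramovich's theorem \cite{Abr} that the gonality of a congruence modular curve is comparable to its area. The analogy holds in much greater generality.

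Let $(G,\cD)$ be a Shimura datum that embeds in the Siegel datum of genus $g$, and assume that the components of $\cD$ are irreducible Hermitian symmetric domains. Let $\U\subset G(\mathbb A_f)$ be a compact open subgroup. We call a prime $p$ \emph{split} if $G_{\Q_p}$ is split and $\U=\U_p\U^p$ with $\U_p$ hyperspecial. Volumes refer to the Bergman metric.

\begin{thmb}
There are constants $p_0$ and $C$, depending only on $g$, with the following property. Let $Y$ be a connected component of $\mathrm{Sh}_{\U}(G,\cD)_{\CC}$ and let $p\ge p_0$ be a split prime. Then
$$p^{-C}\vol(Y)\le\irr(Y)\le C\vol(Y).$$
The lower bound holds for the degree of every generically finite dominant rational map from $Y$ to a ruled variety.
\end{thmb}

The theorem covers spin and unitary Shimura varieties of any rank. Its constants do not depend on $G$, which is essential for Theorem~A. In higher dimension, Brunebarbe \cite{Bru} had shown that the gonality of curves in congruence covers of a fixed variety tends to infinity with the level.

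Abramovich's proof compares the spectral gap of a modular curve with a conformal invariant. We instead reduce modulo $p$, as Ogg \cite{Ogg} and Poonen \cite{Poo} did for curves. We start from a fact used throughout \cite{BDELU}: a canonical form has trace zero on a ruled variety, so the fibres of a map of small degree impose dependent conditions on canonical forms. There are three obstacles to exploiting this.

\begin{enumerate}
\item The known methods for separating points need an adjoint bundle $K_X+L$ with $L$ positive. We construct a difference of two Hecke operators at $p$ that removes poles along the non-ordinary divisor $Z$. It turns a relation for $K_X$ into a relation for $K_X+Z$. For modular curves this is the classical operator $U_p^2-\langle p\rangle$ in weight $p+1$.

\item Over $\CC$, a failure to separate points produces a moving subvariety of small degree, by the Angehrn--Siu method as developed by Chen, Church and Zhao \cite{CCZ}. In characteristic $p$ we need that subvariety to move separably. We obtain it using the Frobenius roots of Blickle, Musta\c t\u a and Smith \cite{BMS}.

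\item Such subvarieties must then be excluded. We show that each of them meets one of its Hecke translates along a definite part of its intersection with $Z$. This forces the existence of a moving subvariety of larger dimension and comparable degree, and we conclude by induction.
\end{enumerate}

Section~\ref{s2} treats the second point and does not involve Shimura varieties. Sections~\ref{s3} and~\ref{s4} treat the other two, and Section~\ref{s5} completes the proofs.

\section{Separable families in positive characteristic}\label{s2}

We use the following standard facts about rational forms of top degree over an algebraically closed field of characteristic $p$. A finite extension of function fields $F'/F$, separable or not, has a nonzero $F$-linear trace $\Tr_{F'/F}$ on such forms. Traces are transitive, and pull-back followed by trace is multiplication by the degree. The Cartier operator $\mathsf C$ commutes with traces and with separable pull-backs, and its kernel is that of $\Tr_{F/F^p}$.

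Suppose that a form is regular, or has at most simple poles, along all extensions of a divisorial valuation of $F$. Then the same holds for its trace, whose residue is the sum of the traces of the residues. Pull-back also preserves these two conditions, and multiplies the pulled-back residue by the ramification index.

\subsection{Setting}\label{set2}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$ of characteristic $p>2n$. Let $L$ be a semiample line bundle such that:
\begin{enumerate}
\item there are $x_0,\dots,x_n\in H^0(X,L)$ for which the $y_i=x_i/x_0$ form a separating transcendence basis of $k(X)$;
\item there is a nonzero map $K_X\to L$.
\end{enumerate}
In particular $L$ is big.

Let $K/k$ be finitely generated of transcendence degree $q$. A \emph{family} over $K$ is an integral closed subscheme $W\subset X_K$ that dominates $X$ and whose function field $k(W)$ is finite and separable over $k(X)$. Its dimension is $r=n-q$, and its degree is $\deg W=L^r\cdot W>0$, computed over $K$. We do not assume that $W$ is geometrically reduced.

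Let $\delta_r$ be the infimum of the degrees of families of dimension $r$, where $k$ may be replaced by any algebraically closed extension. Set $\delta_{>r}=\min_{r'>r}\delta_{r'}$, and note that $\delta_n=(L^n)$.

Write $R_m=H^0(X,L^{\otimes m})\otimes_kK$, and fix a separating transcendence basis $t_1,\dots,t_q$ of $K$. The derivations $\partial/\partial t_l$ act on $R_m$ through the second factor.

\begin{prop}\label{dich}
There are constants $C_0,m_0$, depending only on $n$, with the following property. Let $W_1,\dots,W_s\subset X_K$ be distinct families of dimension $r<n$ and total degree $\delta$. If $\delta_{>r}>C_0\delta$, then there are sections $h_i\in R_{d_i}$, $1\le i\le q$, vanishing on all the $W_j$, such that $\sum d_i\le m_0$ and
$$\Delta=\det(\partial h_i/\partial t_l)$$
is not identically zero on at least one $W_j$.
\end{prop}

\begin{coro}\label{rel}
Let $W_1,\dots,W_s\subset X_K$ be distinct families of dimension zero and total degree $\delta$. Suppose that a nonzero $K$-linear form on $\bigoplus_j(K_X+(2m_0+1)L)|_{W_j}$ vanishes on all global sections over $X_K$. Then $\delta_{>0}\le C_0\delta$.
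\end{coro}

\subsection{Proof of Proposition~\ref{dich}}
The letters $Q,Q_0$ denote powers of $p$, and $\fa^{[Q]}$ is the ideal generated by the $Q$-th powers of the elements of $\fa$. We trivialize $L$ generically by $x_0$.

\step{Step 1. Taylor expansions and Frobenius roots.}
Let $(\cO_j,\fm_j)$ be the local ring of $X_K$ at the generic point of $W_j$. It is a regular localization of $k(X)\otimes_kK$. By separability, its completion is $k(W_j)[[u_1,\dots,u_q]]$, with $k(X)$ in the coefficient field and $u_l=t_l-t_l|_{W_j}$. The Taylor coefficients of $\sigma\in R_m$ are the restrictions of its Hasse derivatives in $t$. They therefore lie in $H^0(W_j,L^{\otimes m})$. Moreover, elements of $\fm_j$ are independent modulo $\fm_j^2$ if and only if their gradients in $t$ are independent on $W_j$.

Since $(y,t)$ is a $p$-basis of $k(X)\otimes_kK$, every $\sigma\in R_m$ has a unique expansion
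$$\sigma=\sum_{0\le\alpha_i,\beta_l<Q}\sigma_{\alpha\beta}^Q\,y^\alpha t^\beta .$$
For an ideal $\fa\subset\cO_j$, one has $\sigma\in\fa^{[Q]}$ if and only if all the \emph{roots} $\sigma_{\alpha\beta}$ lie in $\fa$.

Up to a factor in $k(X)^*$, which is a unit in every $\cO_j$, we have
\begin{equation}\label{root}
\sigma_{\alpha\beta}\in R_{\lceil m/Q\rceil+n+2}.
\end{equation}
Indeed, the Cartier operator of level $Q$ sends $\sigma\,y^{Q-1-\alpha}t^{Q-1-\beta}\,dy\,dt$ to $\sigma_{\alpha\beta}\,dy\,dt$. On $X_K$, the poles of the first form are bounded by $(m+nQ+1)\operatorname{div}(x_0)$. Those of the second are then bounded by $(\lceil m/Q\rceil+n+1)\operatorname{div}(x_0)$, and we apply the map $K_X\to L$.

\step{Step 2. Counting sections.}
Suppose that $h_1,\dots,h_i$ have been constructed, with $0\le i<q$. They vanish on all the $W_j$, and their product $h$ has degree $m$ bounded in terms of $n$. The set $J$ of indices $j$ for which they are independent modulo $\fm_j^2$ is nonempty. We construct $h_{i+1}$.

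For $j\in J$, the ring $\bar\cO_j=\cO_j/(h_1,\dots,h_i)$ is regular of dimension $c=q-i$. Completing $h_1,\dots,h_i$ to a system of formal coordinates, one sees that for $f\in\cO_j$ and $\mu\ge1$,
\begin{equation}\label{adj}
h^{Q-1}f\in\big((h_1,\dots,h_i)+\fm_j^\mu\big)^{[Q]}\iff\bar f\in(\bar\fm_j^\mu)^{[Q]}.
\end{equation}

Fix $j_1\in J$, and let $Y$ be the component of $\{h_1=\dots=h_i=0\}$ containing $W_{j_1}$. After renumbering the $t_l$, the Jacobian criterion shows that $k(Y)$ is finite and separable over $k(X)(t_{i+1},\dots,t_q)$. Let $k'$ be an algebraic closure of $k(t_{i+1},\dots,t_q)$. The reduced component of $Y_{Kk'}$ with function field $k(Y)k'$ is a family of dimension $r+c$, over the ground field $k'$, of degree at most $\deg Y$. Hence $\deg Y>C_0\delta$.

Consider the $K$-linear map
\begin{equation}\label{cond}
R_{Q_0}\longrightarrow\bigoplus_{j\in J}\cO_j/\fm_j^{[Q_0]},\qquad f\longmapsto h^{Q_0-1}f.
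\end{equation}
Filter the $j$-th summand by a monomial order in $u$. The ideal generated by $h^{Q_0-1}$ has length $Q_0^c$, so at most $Q_0^c$ leading monomials occur in the image. The leading coefficient is $K$-linear on each graded piece, and it lies in $H^0(W_j,L^{\otimes(Q_0+(Q_0-1)m)})$. The rank of \eqref{cond} is thus at most
$$\big((m+1)^r\delta+o(1)\big)\,Q_0^{r+c}.$$
Since $L$ is semiample and big and $Y$ dominates $X$, the restriction of $R_{Q_0}$ to $Y$ has dimension at least $(\deg Y/n!-o(1))\,Q_0^{r+c}$. Take $C_0\ge n!\,(m+1)^n$ and $Q_0$ large. Then the kernel of \eqref{cond} contains a section $f$ that does not vanish on $Y$. By \eqref{adj}, $\bar f\in\bar\fm_j^{[Q_0]}$ for every $j\in J$.

\step{Step 3. Bounding the degree and the order.}
Take $Q\gg Q_0$, and let $e$ be the least integer such that $\bar f^e\in\bar\fm_j^{[Q]}$ for all $j\in J$. Then $2\le e\le Q/Q_0$. For some $j\in J$ we have $\bar f^{e-1}\notin\bar\fm_j^{[Q]}$, so $\bar f^{e-1}$ has order less than $cQ$ in $\bar\cO_j$. Consequently $\bar f^e\notin(\bar\fm_j^{2c})^{[Q]}$.

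By \eqref{adj}, all the roots of $h^{Q-1}f^e$ vanish on every $W_j$ with $j\in J$, and one of them has order less than $2c$ in some $\bar\cO_j$. By \eqref{root}, we may regard that root as a section $f_1\in R_{m+n+3}$.

\step{Step 4. Conclusion.}
Let $\mu$ be the least order of $f_1$ in the rings $\bar\cO_j$, $j\in J$. Then $1\le\mu<2n<p$. For a set $I$ of $i+1$ indices, the operator
$$D_I(f)=\det\frac{\partial(h_1,\dots,h_i,f)}{\partial(t_l)_{l\in I}}$$
is a derivation that kills $h_1,\dots,h_i$ and raises degrees by $m$. It lowers the order in each $\bar\cO_j$ by at most one. For a given $j\in J$, these operators span the coordinate derivations of the completion of $\bar\cO_j$. As $\mu<p$, one of them lowers the least order by exactly one.

After $\mu-1$ such operations, we have a section vanishing on all the $W_j$ with $j\in J$, and of order one in some $\bar\cO_{j_0}$. Multiply it by an $i\times i$ minor of $\partial(h_1,\dots,h_i)/\partial t$ that is nonzero on $W_{j_0}$. This minor vanishes on $W_j$ for $j\notin J$, so the product is the required $h_{i+1}$. Its degree is bounded in terms of $n$, which completes the induction. \qed

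\subsection{Proof of Corollary~\ref{rel}}
We may discard the points on which the linear form is zero. Suppose that $\delta_{>0}>C_0\delta$. Take the $h_i$ and $\Delta$ from Proposition~\ref{dich}, let $h=\prod h_i$ have degree $m$, and let $J=\{j:\Delta|_{W_j}\neq0\}$. We lift sections with the Cartier operator, as in \cite{Sch}.

For $Q=p^e$ large, sections $\sigma$ of $K_X+(Q+m)L$ on $X_K$ take arbitrary values at the points $W_j$. Set
$$\eta=\Delta\cdot\mathsf C^e(h^{Q-1}\sigma\,dt)/dt\ \in H^0(X_K,K_X+(2m+1)L).$$
For $j\in J$ we have $h^{Q-1}\fm_j\subset\fm_j^{[Q]}$ and $h^{Q-1}\notin\fm_j^{[Q]}$. So $\sigma\mapsto\eta$ induces a surjection between the fibres at $W_j$. Thus $\eta$ takes arbitrary values at the $W_j$ with $j\in J$, and vanishes at the others. Multiplying by a power of $x_0$, we contradict the hypothesis. \qed

\section{Hecke correspondences along the non-ordinary divisor}\label{s3}

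\subsection{Setting}\label{set3}
We use the notation of Theorem~B, and put $n=\dim\cD$. From now on, \emph{bounded} and \emph{large} refer to constants depending only on $g$. The letter $C$ denotes such a constant, which may change from line to line, and $p$ is a large split prime.

By \cite[Lemma~2.3.1]{Kis10} and Zarhin's trick, which multiplies $g$ by $8$, we may assume that $\U$ preserves a self-dual symplectic lattice $\Lambda$ and that the reductive model of $G$ over $\Z_p$ is closed in $\mathrm{GSp}(\Lambda_{\Z_p})$. We replace $\U$ by the kernel of its action on $\Lambda/3\Lambda$. This replaces $Y$ by a cover of bounded degree.

A Hodge cocharacter defined over $\Z_p$ gives a Lagrangian splitting $\Lambda_{\Z_p}=\Lambda^0\oplus\Lambda^1$. Let $M$ be its centralizer in $G$, and put $\fn=\operatorname{Lie}G\cap\operatorname{Hom}(\Lambda^0,\Lambda^1)$. We view $\fn$ as a module of symmetric bilinear forms on $\Lambda^0$. Set $T=\Lambda^0/p$ and $\bar\fn=\fn/p$.

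We use the following known results.

\begin{enumerate}
\item[(S1)] \emph{Models} \cite{Kis10,MP19}. The integral canonical model $\cS$ is smooth, and is finite and unramified over the Siegel moduli scheme of level $3$. It has a smooth projective toroidal compactification, which maps to a toroidal compactification of the Siegel scheme. The abelian scheme $A$ extends to it as a semi-abelian scheme, with Hodge bundle $\mathcal E$, and $\omega=\det\mathcal E$ is semiample.

Let $X$ be a connected component of a geometric special fibre of this compactification, and let $X^{\rm ord}$ be the ordinary locus of its interior. As $p$ is split, $X^{\rm ord}$ is dense \cite{Wor}. The same result applies to the Shimura varieties at the boundary, so the boundary divisors are generically ordinary.

\item[(S2)] \emph{Smoothness of the zip map} \cite{Zha,GK,And}. The morphism from $X$ to the stack of $G$-zips is smooth. Concretely, there are a smooth surjection $X^\sharp\to X$, a trivialization $\mathcal E\simeq T\otimes\cO$ on $X^\sharp$ compatible with the $M$-structure, and a smooth morphism $\gamma\colon X^\sharp\to G_k$, such that the Verschiebung $V\colon\mathcal E\to\mathcal E^{(p)}$ is the block $\gamma_{00}$ of $\gamma$ on $\Lambda^0$.

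\item[(S3)] \emph{The ordinary locus} \cite{HK,SZ}. On the ordinary locus, the \'etale Tate module $\mathbb T$ of $A$ is associated with $\Lambda^0$ through an $M(\Z_p)$-torsor. The isomorphism $\operatorname{dlog}\colon\mathbb T\otimes\cO\to\mathcal E$ respects the $M$-structures. The group $M(\Q_p)$ acts on the perfection of the torsor by $p$-power quasi-isogenies that preserve the crystalline tensors and the level structure. The completion of $X^{\rm ord}$ at a closed point is the subtorus of the Serre--Tate torus with cocharacter group $\fn$.

\item[(S4)] \emph{Monodromy} \cite{KS}. The monodromy group of this torsor over $X^{\rm ord}$ contains the image of $M^{\rm sc}(\Z_p)$, where $M^{\rm sc}$ is the simply connected cover of the derived group of $M$.

\item[(S5)] \emph{Equality of points} \cite[Cor.~1.3.11]{Kis17}. Two points of $\cS(\bar{\mathbb F}_p)$ are equal if there is an isomorphism between their abelian varieties that respects polarizations, level structures and crystalline tensors.
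\end{enumerate}

\begin{lemm}\label{L}
There is a bounded $\ell$ such that $L=\omega^{\otimes\ell}$ satisfies the conditions of Setting~\ref{set2}.
\end{lemm}

\begin{proof}
A fixed power $L_0$ of $\omega$ defines an immersion of the Siegel scheme of level $3$ over $\Z[1/3]$, by sections that extend to the boundary \cite[Ch.~V]{FC}. Since $\cS$ is unramified over that scheme, $L_0$ satisfies the first condition. In particular $\eta_0=x_0^{n+1}dy$ is a nonzero section of $K_X+(n+1)L_0$.

Let $D$ be the boundary. Homogeneous line bundles on an irreducible domain are proportional, and for given $g$ the ratio between $\omega$ and the canonical bundle takes finitely many values. So $u(K_X+D)\sim wL_0$ for bounded positive integers $u,w$. This holds over $\CC$, and hence on $X$ by specialization. Multiplication by $\eta_0^{u-1}$ now maps $K_X$ to a bounded power $L$ of $L_0$.
\end{proof}

\subsection{Special subspaces}
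Choose a split maximal torus of $M$ and a positive system containing the roots of $\fn$. Since the domain is irreducible, exactly one simple root $\alpha$ occurs in $\fn$, and it is long. The root vector $e_\alpha$ has square zero on $\Lambda$. So the coroot $\alpha^\vee$ splits $T$ as $B_\alpha\oplus B'_\alpha$, with weights $-1$ and $0$. Here $B_\alpha$ is the image of $e_{-\alpha}$, and $B'_\alpha$ is the radical of the bilinear form $e_\alpha$. Put $\beta=\dim B_\alpha\le g$.

We call the $M$-translates of $B_\alpha$ \emph{special}, and those of $B'_\alpha$ \emph{cospecial}. The stabilizers of $B_\alpha$ and $B'_\alpha$ are the opposite parabolic subgroups $P,P'$ of $M$ defined by $\alpha^\vee$. For $B'=mB'_\alpha$, the vector $e_{B'}=m\cdot e_\alpha\in\bar\fn$ is well defined up to a scalar.

\begin{lemm}\label{grp}
Let $B_0\subset T$ be special. Let $H$ be the group of $\Fp$-points of the unipotent radical of its stabilizer.
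\begin{enumerate}
\item The $p$-group $H$ acts trivially on $B_0$ and on $T/B_0$, and fixes no special subspace other than $B_0$.
\item The vectors $e_{B'}$, for $B'\subset T$ cospecial and complementary to $B_0$, span $\bar\fn$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may take $B_0=B_\alpha$. The unipotent radical $R$ of $P$ lowers the weights of $\alpha^\vee$, so it acts trivially on $B_0$ and $T/B_0$. It is a vector group, acting on $\bar\fn$ and on the opposite module $\bar\fn^-$ by polynomials of degree at most $2<p$. Hence $H$ and $R$ have the same invariants, and their orbits have the same spans.

For large $p$, both $M$-modules are absolutely irreducible. The $R$-invariants of $\bar\fn^-$ therefore form the extreme weight space of $\alpha^\vee$, which is the line of $e_{-\alpha}$. If $H$ fixes $mB_\alpha$, then it fixes $m\cdot e_{-\alpha}$, and so $mB_\alpha=B_\alpha$. This proves (1). Since $RP'$ is dense in $M$ and $P'$ preserves the line of $e_\alpha$, the orbit $R\cdot e_\alpha$ spans $\bar\fn$. This proves (2).
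\end{proof}

Let $\Ha=\det V\in H^0(X,\omega^{\otimes(p-1)})$ be the Hasse invariant, and let $Z$ be its reduced zero divisor. It is nonempty because $\omega$ is big. Its generic points lie in the interior by (S1).

\begin{lemm}\label{Z}
One has $\operatorname{div}(\Ha)=\beta Z$, and the pair $(X,Z)$ is purely log terminal. At a generic point of $Z$, the kernel of $V$ is special and all iterates of $V$ have the same rank.
\end{lemm}

\begin{proof}
By (S2), we may work on $G_k$. The function $\det\gamma_{00}$ is invertible on the big cell. The complement of the big cell is the preimage of the irreducible Schubert divisor of the flag variety. Restricting to the $\mathrm{SL}_2$ attached to $\alpha$ shows that the order of vanishing is $\beta$.

On the open double coset of this divisor, the kernel of $\gamma_{00}$ is special. At the reflection $s_\alpha$, the block $\gamma_{00}$ is the projection onto $B'_\alpha$. The assertion on iterates holds there, and hence generically.

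Finally, Schubert varieties are strongly $F$-regular \cite{LRT}, and so is $Z$ by smoothness. Then $(X,Z)$ is purely log terminal by \cite[Thms.~3.3 and 4.9]{HW}.
\end{proof}

Thus a local section of $K_X+Z$ is regular along every divisorial valuation centred in its domain, except for the components of $Z$.

\subsection{The correspondences}
Let $x$ be a geometric point of $X^{\rm ord}$. We identify $\mathbb T_x/p$ with the group of points of $\ker(V\colon A_x^{(p)}\to A_x)$. Let $B\subset\mathbb T_x/p$ be zero, special, cospecial or the whole space.

The preimage of $B$ in $\mathbb T_x\simeq\Lambda^0$ is $m\Lambda^0$, for an element $m\in M(\Q_p)$ of similitude factor $1$. Indeed, let $z\in M(\Q_p)$ act by $p$ on $\Lambda^0$ and by $p^{-1}$ on $\Lambda^1$. In a suitable frame, $m$ is respectively $z$, $z\alpha^\vee(p)$, $\alpha^\vee(p)^{-1}$ or $1$. By (S3), this lattice defines a point $x_B$ of $\cS$, with abelian variety
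\begin{equation}\label{AB}
A_B=A_x^{(p)}/\mathcal L_B,\qquad\mathcal L_B=B+(B^\perp\cap\ker F)\subset A_x^{(p)}[p].
\end{equation}
When $B$ is the whole space, $x_B=x$. When $B=0$, the abelian variety is $A_x^{(p^2)}$, and we write $b_0(x)$ for $x_B$. When $B$ is special, the sublattice $p\mathbb T_x\subset\mathbb T_{x_B}$ defines a cospecial subspace $B'$, and
\begin{equation}\label{comp}
(x_B)_{B'}=b_0(x).
\end{equation}

Let $a\colon\tilde X\to X^{\rm ord}$ be the finite \'etale cover parametrizing either the special or the cospecial subspaces. It is connected by (S4). The rule $b(x,B)=x_B$ is a morphism on the perfection of $\tilde X$. It descends to $\tilde X$, because \eqref{AB} is defined there and $\cS$ is finite and unramified over the Siegel scheme.

In Serre--Tate coordinates, $b$ and $b_0$ restrict a bilinear form on $\mathbb T_x$ to the sublattice $\mathbb T_{x_B}$. Their local degrees are therefore at most $p^{2n}$. The pair $(x,B)$ is determined by $x_B$ and a subspace of $\mathbb T_{x_B}/p$. So these maps are generically finite and dominate a component of the special fibre, and
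\begin{equation}\label{degs}
\deg a,\ \deg b,\ \deg b_0\le p^C.
\end{equation}
For $B'$ cospecial, the form $e_{B'}$ vanishes on $B'\times B'$. Regarding it as a tangent vector, we get
\begin{equation}\label{kill}
db_{(x,B')}(e_{B'})=0.
\end{equation}

Now let $x$ be the generic point of $X$, with values in a separable closure $\Omega$ of $k(X)$. Let $v$ be a valuation of $\Omega$ that extends the order along a component of $Z$, and let $O$ be its ring. We write $\equiv$ for equality after reduction.

\begin{prop}\label{cong}
Let $B_0\subset\mathbb T_x/p$ be the group of points that reduce to zero.
\begin{enumerate}
\item The subspace $B_0$ is special.
\item The reduction of $x_B$ depends only on $B\cap B_0$ and $B+B_0$.
\item One has $x_{B_0}\equiv b_0(x)$, and $x_{B'}\equiv x$ for every cospecial complement $B'$ of $B_0$.
\end{enumerate}
\end{prop}

\begin{proof}
We work over the completion of $O$, whose fraction field is algebraically closed.

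(1) The map $\operatorname{dlog}$ identifies $\mathbb T_x/p$ with the solutions of $Vu=u^{(p)}$ in $\mathcal E$, and $B_0$ with the solutions that reduce to zero. By Lemma~\ref{Z}, $\dim B_0=\beta$. A complement of $B_0$ spans a direct summand $\mathcal E_1$ on which $V$ is bijective, and $V\equiv0$ on $\mathcal E/\mathcal E_1$.

Write the complements of $\mathcal E_1$ as graphs of matrices $\varphi$. The map $\Sigma\mapsto V^{-1}(\Sigma^{(p)})$ takes the form $\varphi\mapsto V_1^{-1}(\varphi^{(p)}V_2-V_3)$, with $V_1$ invertible and $V_2\equiv0$. It is a strict contraction. Its fixed point is a $V$-stable summand of rank $\beta$ on which $V\equiv0$, so it is generically the span of $B_0$.

Over the fraction field, $V$ lies in the image of $M$ by (S2). Hence the contraction preserves special subspaces. Start the iteration at a special lift of the kernel of the reduction of $V$, which exists because $M/P$ is smooth. The limit is special.

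(2) Let $\mathcal L$ be the flat closure of $\mathcal L_B$. Its special fibre is Lagrangian, and is the product of an \'etale, a multiplicative and a local-local group. The first is $(B+B_0)/B_0$, and it determines the second by orthogonality.

Let $\mathcal G$ be the quotient of the connected part of $A^{(p)}[p^\infty]$ by its multiplicative part. The third factor is the reduction of the corresponding subquotient of $\mathcal L$, a finite flat Lagrangian subgroup of $\mathcal G[p]$. As $\mathcal G$ is generically ordinary, this subgroup is determined by its generic points, which form the group $B\cap B_0$.

So the reduction of $\mathcal L$ depends only on $B\cap B_0$ and $B+B_0$. When two such reductions agree, the natural quasi-isogeny between the two quotients reduces to an isomorphism. It respects polarizations and level structures. It respects the crystalline tensors generically, and hence on the special fibre, because they are horizontal sections of an isocrystal. The whole construction is defined over $\bar{\mathbb F}_p$, so we can apply (S5) at a dense set of closed points. The two reduced points are equal.

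(3) The subgroup of $\mathcal G[p]$ above is $\ker F$ when $B\cap B_0=0$, and $\ker V$ when $B\supset B_0$. The special fibre of $\mathcal G$ is superspecial, because $V$ vanishes on its invariant differentials. So $\ker F$ and $\ker V$ have the same reduction. It remains to compare $B_0$ with $0$, and $B'$ with the whole space, as in (2).
\end{proof}

By (3), the cospecial correspondence maps to $X$, and the special one maps to the same component $X'$ as $b_0$. Since $b_0^*\omega=\omega^{\otimes p^2}$ on a model where $b_0$ is a morphism,
\begin{equation}\label{vols}
(L^n)_{X'}\le p^{2n}(L^n)_X.
\end{equation}

\begin{lemm}\label{height}
On a normal projective model of $\tilde X$ where $a$ and $b$ are morphisms, one has $b^*Z\ge a^*Z$.
\end{lemm}

\begin{proof}
The divisor $a^*Z$ is nef. By the negativity lemma, applied to the Stein factorization of $b$, it is enough to consider a valuation $w$ lying over a prime divisor of the target of $b$. If that divisor is not in $Z$, both semi-abelian reductions are ordinary and both multiplicities are zero.

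Otherwise $A$ has good reduction at $w$. If an isogeny $\psi\colon A_1\to A_2$ is generically \'etale, the functoriality of $V$ gives
$$w(\Ha A_1)=w(\Ha A_2)+(p-1)\,w(\det\psi^*)\ge w(\Ha A_2).$$
Apply this to $A^{(p)}/B\to A$ and to the dual of $A^{(p)}/B\to A_B$. The valuation of the Hasse invariant is unchanged by duality \cite[Prop.~2]{Far}, so $w(\Ha A_B)\ge w(\Ha A)$.
\end{proof}

\subsection{Removing the poles}
Let $(a,b)$ be the special correspondence. For a rational $n$-form $\eta$ on $X$, define a form on $X'$ by
$$\Theta\eta=b_{0*}\eta-b_*a^*\eta,$$
where the direct images are traces.

\begin{prop}\label{op}
The operator $\Theta$ maps $H^0(X,K_X+Z)$ into $H^0(X',K_{X'})$.
\end{prop}

\begin{proof}
Let $D$ be a prime divisor of $X'$. By Lemma~\ref{Z}, the forms $\eta$ and $a^*\eta$ have poles only along valuations lying over components of $Z$, and these poles are simple. It is thus enough to show that each component $Z_1$ contributes zero to $\Res_D\Theta\eta$.

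Let $E$ be a valuation of $k(\tilde X)$ lying over $Z_1$ and over $D$, with ramification index $e_E$ over $Z_1$. It defines a point $\xi\in Z_1\times D$, and contributes
$$e_E\,[k(E):k(\xi)]\,\Tr_{k(\xi)/k(D)}(\Res_{Z_1}\eta)$$
to the residue of $b_*a^*\eta$. This is zero if $k(\xi)/k(Z_1)$ is inseparable, since the pull-back of a top form then vanishes. Otherwise, the sum of $e_E[k(E):k(\xi)]$ over all $E$ with a given $\xi$ is the number of special $B$ for which $x_B$ reduces to a fixed geometric point over $\xi$.

By Proposition~\ref{cong}(2), this set of subspaces is stable under the $p$-group $H$ of Lemma~\ref{grp}. By that lemma, its cardinality is $1$ modulo $p$ if it contains $B_0$, and $0$ modulo $p$ otherwise. The one remaining term cancels the contribution of $b_{0*}\eta$, because $x_{B_0}\equiv b_0(x)$.
\end{proof}

\section{The degree estimate}\label{s4}

\subsection{The main statement}
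We keep Setting~\ref{set3}, with $L$ as in Lemma~\ref{L}.

\begin{theo}\label{deg}
Every family on $X$ of positive dimension has degree at least $p^{-C}(L^n)$.
\end{theo}

\subsection{Proof of Theorem~\ref{deg}}
Let $W\subset X_K$ be a family of dimension $1\le r<n$ and degree $\delta$. Since $\delta_n=(L^n)$, it suffices to prove that
\begin{equation}\label{goal}
\delta_{>r}\le p^C\delta .
\end{equation}
We may assume that $\delta_{>r}>C_0\delta$. In this proof $(a,b)$ is the cospecial correspondence, and $N\le p^C$ is a common bound for $\deg a$ and $\deg b$.

For a prime divisor $E$ on the normalization of $W$, put $w_E=L^{r-1}\cdot E\ge0$. If $\sigma\in R_m$ is nonzero on $W$, then
\begin{equation}\label{prod}
\sum_Ew_E\ord_E\sigma=m\deg W.
\end{equation}

\step{Step 1. Most of $W\cap Z$ is \'etale over $X$.}
Apply Proposition~\ref{dich} to $W$, and let $\Delta_1$ be the resulting determinant. Call $E$ \emph{good} if $\ord_EZ>0$ and $\ord_E\Delta_1=0$. By the Jacobian criterion, the local ring of $W$ at the centre of a good $E$ is essentially \'etale over that of $X$. So this centre is a regular point of $W$, it lies over a generic point of $Z$, and $\ord_EZ=1$.

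For any $E$, let $\eta$ generate $K_X$ at the image of its centre. We claim that
\begin{equation}\label{diff}
\ord_E\eta\le\ord_E\Delta_1,
\end{equation}
where $\eta$ is viewed as a top form on $k(W)/k$. Choose general $k$-linear combinations $g_1,\dots,g_q$ of local generators of the ideal of $W$, with the $h_i$ included among the generators. They form a regular sequence, and $\Delta_g=\det(\partial g_i/\partial t_l)$ satisfies $\ord_E\Delta_g\le\ord_E\Delta_1$. By adjunction, $\eta/\Delta_g$ generates the dualizing module of $\{g=0\}$. By duality, every regular form on the normalization of $W$ is locally a multiple of this generator. This proves \eqref{diff}.

Lemma~\ref{Z} gives $\ord_EZ\le\ord_E\eta+1$. Hence $\ord_EZ\le2\ord_E\Delta_1$ whenever $E$ is not good. The divisor $Z$ is numerically equivalent to $\frac{p-1}{\ell\beta}L$, so for large $p$ equation \eqref{prod} yields
\begin{equation}\label{mass}
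\sum_{E\text{ good}}w_E\ge\Big(\frac{p-1}{\ell\beta}-2m_0\Big)\delta\ge\delta.
\end{equation}

\step{Step 2. A second branch through each good divisor.}
Embed $k(W)$ in $\Omega$. Let $E$ be good, with local ring $\cO_E$, and extend $\ord_E$ to a valuation $v$ of $\Omega$. Let $B'$ be a cospecial complement of the subspace $B_0$ attached to $v$.

By Proposition~\ref{cong}(3), the point $x_{B'}$ defines a homomorphism from the local ring of $X$ along $Z$ to $O$ that is congruent to the inclusion. By Hensel's lemma it extends to a homomorphism
$$\iota_{B'}\colon\cO_E\to O,$$
again congruent to the inclusion. Both maps take values in the strict henselization of the discrete valuation ring $O\cap k(\tilde X)$. Its ramification index over $X$ is at most $N$, so
\begin{equation}\label{close}
v(\iota_{B'}(f)-f)\ge1/N\qquad(f\in\cO_E).
\end{equation}

We claim that for some $B'$, the map $\iota_{B'}$ is not the identity on $K$. Suppose otherwise. Take $t\in K\smallsetminus k$ and write $t=f^{p^e}$, with $f\in k(W)$ and $df\ne0$. Then $\iota_{B'}(f)=f$ for every $B'$. Since $k(W)$ is separable over $k(X)$, differentiation shows that $df$ is the pull-back of a covector by $db_{(x,B')}$. By \eqref{kill}, $df(e_{B'})=0$ for every $B'$. Lemma~\ref{grp}(2) gives $df=0$, a contradiction.

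Fix such a map $\iota=\iota_{B'}$. The homomorphism $\mathrm{id}\otimes\iota\colon k(X)\otimes_kK\to\Omega$ defines a family $W'\subset X_K$, possibly equal to $W$. It is the image under $a$ of a component $\tilde W$ of $b^{-1}(W)$ that dominates $W$. There are at most $N$ such components. They dominate $\tilde X$, so Lemma~\ref{height} gives
$$\deg W'\le(a^*L)^r\cdot\tilde W\le(b^*L)^r\cdot\tilde W\le N\delta.$$
By \eqref{mass}, a single $W'$ occurs for a set $\mathcal I$ of good divisors with
\begin{equation}\label{mass2}
\sum_{E\in\mathcal I}w_E\ge\delta/N.
\end{equation}

\step{Step 3. Amplification by Frobenius.}
Let $Q$ be the least power of $p$ greater than $m_0N^3$. Regard $W$ and $W'$ as families over the subfield $K^Q$. By separability their function fields do not change, so their degrees are multiplied by $[K:K^Q]=Q^q$.

Suppose that $\delta_{>r}>C_0Q^n(N+1)\delta$. Proposition~\ref{dich} then gives sections $h_1,\dots,h_q$ with coefficients in $K^Q$ that vanish on both families. Their determinant $\Delta=\det(\partial h_i/\partial\tau_l)$, where $\tau_l=t_l^Q$, has degree at most $m_0$ and is nonzero on one of the two families.

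Fix $E\in\mathcal I$, with $v$ and $\iota$ as in Step~2, and set $\varepsilon=\min_lv(\iota\tau_l-\tau_l)$. By \eqref{close}, $\varepsilon\ge Q/N$. Moreover $\varepsilon$ is finite. Indeed, $K$ is separable over $k(t_1,\dots,t_q)$, so two congruent embeddings of $K$ that agree on the $t_l$ are equal.

Trivialize $L$ at the relevant generic point of $Z$. Each $h_i$ vanishes under both embeddings of $K^Q$, so Taylor's formula gives
$$v\Big(\sum_l\frac{\partial h_i}{\partial\tau_l}\Big|_W\,(\iota\tau_l-\tau_l)\Big)\ge2\varepsilon .$$
Multiplying by the adjugate matrix, we find $v(\Delta|_W)\ge\varepsilon$. Exchanging the two embeddings gives $v(\Delta|_{W'})\ge\varepsilon$ as well.

\step{Step 4. Conclusion.}
The two embeddings are congruent, so $v$ has the same centre in $X_K$ on $W'$ as on $W$. This centre has dimension $r-1$. Hence $v$ determines a prime divisor $E'$ on the normalization of $W'$, with $w_{E'}\ge w_E$. As $v(Z)=1$, the valuation $\ord_{E'}$ is a positive integer multiple of $v$. Distinct $E\in\mathcal I$ have distinct centres, and so give distinct $E'$.

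Apply \eqref{prod} to $\Delta$, on whichever of $W$ and $W'$ it is nonzero, with degrees computed over $K$. By \eqref{mass2},
$$m_0N\delta\ \ge\ \frac QN\sum_{E\in\mathcal I}w_E\ \ge\ \frac{Q\,\delta}{N^2}.$$
This contradicts the choice of $Q$. Therefore $\delta_{>r}\le C_0Q^n(N+1)\delta$, which proves \eqref{goal}. \qed

\section{End of the proofs}\label{s5}

\subsection{Proof of Theorem B}
Let $X'_{\CC}$ be the toroidal compactification of the cover of $Y$ introduced in Setting~\ref{set3}. Its degree over $Y$ is bounded. By the Hirzebruch--Mumford proportionality principle, $(L^n)$ is comparable to $\vol(Y)$. For the lower bound, it is therefore enough to show that a ruled subfield of $\CC(X'_{\CC})$ of finite index $e$ satisfies $e\ge p^{-C}(L^n)$.

\step{Step 1. Reduction modulo $p$.}
Extend the $p$-adic valuation to $\CC$. Its residue field $k$ is algebraically closed. Let $X'$ be the special fibre of the smooth model of $X'_{\CC}$. Its generic point defines a valuation of $\CC(X'_{\CC})$ with residue field $k(X')$.

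The residue field $K_1$ of the ruled subfield has index at most $e$ in $k(X')$, and hence transcendence degree $n$. We use the ruled residue theorem \cite{Ohm}: if the residue field of a valuation on $F(u)$ is transcendental over that of $F$, it is a simple transcendental extension of a finite extension of the latter. Thus $K_1$ is ruled.

The trace to $K_1$ of a regular $n$-form on $X'$ is regular along every divisor of a model $S\times\mathbb P^1$ of $K_1$. So it is zero.

\step{Step 2. A relation for an adjoint bundle.}
The map $b_0$ is bijective on ordinary geometric points, so it sends some component $X$ to $X'$. Put $K=K_1^p$. If $\eta\in H^0(X,K_X+pZ)$, then $\mathsf C\eta\in H^0(X,K_X+Z)$. Proposition~\ref{op} and Step~1 give
$$\mathsf C\Tr_{k(X')/K_1}(\Theta\eta)=\Tr_{k(X')/K_1}(\Theta\,\mathsf C\eta)=0.$$
Equivalently,
\begin{equation}\label{trace}
\Tr_{k(X')/K}(\Theta\eta)=0\qquad\text{for all }\eta\in H^0(X,K_X+pZ).
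\end{equation}
Let $m_1=2m_0+1$. We have $\ell\beta m_1Z\sim(p-1)m_1L$, so for large $p$ there is a nonzero map $L^{\otimes m_1}\to\cO_X(pZ)$. Hence \eqref{trace} applies to the sections of $K_X+m_1L$.

The embeddings $b_0^*\colon K\to k(X)$ and $b^*\colon K\to k(\tilde X)$ define closed points $W_0,W_1$ of $X_K$. They are families because $a$ is \'etale. By \eqref{degs}, their degrees are at most $p^Ce$. The two terms of \eqref{trace} are $K$-linear forms in the values of $\eta$ at $W_0$ and at $W_1$, and the first of these forms is nonzero.

We check that $W_0\neq W_1$. Otherwise $t(x_B)=t(b_0(x))$ for all $t\in K$ and generic $(x,B)$. By \eqref{comp}, $t(y)=t(y_{B'})$ for generic $y\in X'$ and some cospecial $B'$. The same then holds for every $B'$, because the cospecial cover is connected. Take $t\notin k$ and write it as $f^{p^j}$ with $df\ne0$. By \eqref{kill}, $df$ vanishes on all the $e_{B'}$, which contradicts Lemma~\ref{grp}(2).

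\step{Step 3. The lower bound.}
Corollary~\ref{rel} now gives $\delta_{>0}\le p^Ce$ on $X$. By Theorem~\ref{deg} and \eqref{vols}, we obtain $(L^n)_{X'}\le p^Ce$. This intersection number is the same on $X'_{\CC}$, so the lower bound follows.

\step{Step 4. The upper bound.}
This step takes place over $\CC$ and does not use $p$. Let $Y_1$ be any arithmetic quotient of the same domain that is covered by the interior of $X'_{\CC}$ with bounded degree $j$. By the proof of Lemma~\ref{L}, after replacing $L$ by a bounded power we may regard its sections as automorphic forms for a power of the canonical automorphy factor. They define a generically finite map.

The norms of these sections to $Y_1$ pull back to sections of $L^{\otimes j}$. They also define a generically finite map. Indeed, their values at a general point of $Y_1$ form the Chow form of the image of its fibre. A general linear projection gives a dominant map $Y_1\dashrightarrow\mathbb P^n$ of degree at most $j^n(L^n)$. Taking $Y_1=Y$ completes the proof. \qed

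\subsection{Proof of Theorem A}
Let $\Lambda_d=U^{\oplus2}\oplus E_8(-1)^{\oplus2}\oplus\langle-2d\rangle$. By the Torelli theorem, $\mathcal F_d$ is birational to $Y_1=\widetilde{\mathrm O}^+(\Lambda_d)\backslash\cD^+$, where the tilde denotes the kernel of the action on the discriminant group. By \cite{GHS07b}, the volume of $Y_1$ is, up to a bounded factor,
$$d^{10}\prod_{l\mid d,\ l\text{ prime}}(1+l^{-10})\ \asymp\ d^{10}.$$

Take $G=\mathrm{GSpin}(\Lambda_d\otimes\Q)$, and let $\U$ be the intersection of $G(\mathbb A_f)$ with the units of the Clifford algebra of $\Lambda_d\otimes\widehat{\Z}$. The Kuga--Satake construction makes this a datum of Hodge type, with $g$ independent of $d$. The image of $\U$ in the special orthogonal group is the discriminant kernel \cite[\S\S2--3]{MP16}. Hence $Y=\widetilde{\mathrm{SO}}^+(\Lambda_d)\backslash\cD^+$ is a connected component of the Shimura variety, and $Y\to Y_1$ has degree at most $2$. Step~4 above gives $\irr(\mathcal F_d)\le Cd^{10}$.

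If $p\nmid2d$, the quadratic lattice $\Lambda_d\otimes\Z_p$ is unimodular of odd rank, so $p$ is split. The least prime $p\ge p_0$ not dividing $2d$ is at most $C(1+\nu(d))^2$. Theorem~B gives
$$\irr(\mathcal F_d)\ge\tfrac12\irr(Y)\ge\tfrac12\,p^{-C}\vol(Y),$$
and the lower bound in Theorem~A follows. \qed

\end{document}
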